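\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\title[Hessian Estimates for G\aa rding Equations]{Hessian Estimates for G\aa rding Equations:\\ a Rank Criterion and the Sharp H\"older Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study interior regularity for $P(D^2u)=f$, where $P$ is an elliptic hyperbolic polynomial of any degree, with no symmetry, and $f$ is positive and H\"older continuous. All viscosity solutions are classical if every nonzero nonnegative matrix on the boundary of the G\aa rding cone has rank one, both as a matrix and relative to $P$. In general, $C^{1,\alpha}$ solutions are classical for $\alpha>\frac{r-1}{r+1}$, where $r$ is the largest rank relative to $P$ of such a matrix. Under a condition on the faces of the cone, which the standard operators satisfy, the rank criterion is also necessary and the exponent is optimal.
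\end{abstract}

\maketitle

\section{Introduction}

The real, complex and quaternionic Hessian and Monge--Amp\`ere equations all have the form
\begin{equation}\label{eq}
P(D^2u)=f\qquad\text{in } B_1\subset\R^n,\quad n\ge2,
\end{equation}
with $P$ hyperbolic in the sense of G\aa rding \cite{Ga}. The study of this class goes back to Caffarelli--Nirenberg--Spruck \cite{CNS}, and Harvey--Lawson \cite{HL} developed it without symmetry assumptions.

Let $P$ be a homogeneous polynomial of degree $k$ on the space $\cS^n$ of symmetric matrices, with $P(I)=1$. We call $P$ a \emph{G\aa rding operator} if
\[
P(M+sI)=\prod_{i=1}^k\bigl(s+\lambda_i(M)\bigr)\quad\text{with real }\lambda_1(M)\ge\dots\ge\lambda_k(M),
\]
and if $\lambda_k(M)\ge0$ and $\lambda_1(M)>0$ for every nonzero $M\ge0$. These two inequalities say that $P$ is elliptic and involves all $n$ variables. The G\aa rding cone is $\Gamma=\{\lambda_k>0\}$. A continuous function $u$ is a \emph{viscosity solution} of \eqref{eq} if test functions $\varphi$ from above satisfy $D^2\varphi\in\Gamma$ and $P(D^2\varphi)\ge f$, while test functions from below satisfy $D^2\varphi\notin\Gamma$ or $P(D^2\varphi)\le f$. Throughout, $f\in C^{\gamma}(B_1)$ with $0<\gamma<1$, and $\inf f>0$.

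Interior regularity has been decided one operator at a time. For $\sigma_2$ it holds, by Heinz \cite{He} for $n=2$, Warren--Yuan \cite{WY} and Qiu \cite{Qi} for $n=3$, and Shankar--Yuan \cite{SY} and Fan \cite{Fan} for $n=4$. Li--Wu \cite{LW} settled all dimensions, and Chen--Zhou--Zhu \cite{CZZ} allowed H\"older right-hand sides. It also holds for $u_{11}u_{22}=1$, by Mooney--Savin \cite{MS}. It fails for $\sigma_k$ with $k\ge3$ \cite{Po,U90}, and for the complex Monge--Amp\`ere operator in $\mathbb C^2$, although that operator is quadratic \cite{Bl}. This raises the following question.

\begin{problem}\label{prob}
Which G\aa rding operators have interior Hessian estimates? For the others, how much initial regularity rules out singularities?
\end{problem}

Our answer is algebraic. Let $\rk_PM$ be the number of nonzero $\lambda_i(M)$. For a subspace $V\subset\R^n$ with orthogonal projection $\Pi_V$, put
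\[
r(V)=\rk_P\Pi_V .
\]
We call $V$ \emph{degenerate} if $r(V)<k$, that is, if $P(\Pi_V)=0$. This includes $V=0$. We say that $P$ has \emph{simple faces} if for each degenerate $V\ne0$ there is $A\in\overline\Gamma$ with $\rk_P(A+\Pi_V)=k-1$. In other words, $\Pi_V$ lies in a face of $\overline\Gamma$ that contains a simple zero of $P$.

\begin{theorem}\label{T1}
Let $P$ be a G\aa rding operator such that
\begin{equation}\label{R}
\dim V=r(V)=1\qquad\text{for every degenerate } V\neq0 .
\end{equation}
Then every viscosity solution of \eqref{eq} belongs to $C^{2,\gamma}_{\rm loc}(B_1)$, and
\[
\|u\|_{C^{2,\gamma}(B_{1/2})}\le C\bigl(P,\gamma,\inf f,\|f\|_{C^\gamma},\|u\|_{L^\infty(B_1)}\bigr).
\]

Conversely, suppose that $P$ has simple faces and \eqref{R} fails. Then $P(D^2u)=1$ has a Lipschitz viscosity solution that is not $C^{1,1}$. It also has a sequence of smooth solutions, bounded in $C^1(B_1)$, whose Hessians are unbounded on $B_{1/2}$.
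\end{theorem}

\begin{theorem}\label{T2}
Let $P$ be a G\aa rding operator for which \eqref{R} fails, and let $r$ be the maximum of $r(V)$ over degenerate $V$. If a viscosity solution of \eqref{eq} belongs to $C^{1,\alpha}(B_1)$ with
\[
\alpha>\frac{r-1}{r+1},
\]
then $u\in C^{2,\gamma}_{\rm loc}(B_1)$, with an estimate in terms of $\|u\|_{C^{1,\alpha}}$. If $P$ has simple faces, the exponent is optimal: there is a singular solution of $P(D^2u)=1$ in $C^{1,\frac{r-1}{r+1}}$ when $r\ge2$, and a Lipschitz one when $r=1$.
\end{theorem}

These theorems solve Problem \ref{prob} for operators with simple faces. Here are some examples, up to normalization.

\smallskip
(a) Every quadratic G\aa rding operator has simple faces, with $A=0$. So it has interior regularity if and only if $P(\Pi_V)>0$ for every $2$-plane $V$. This holds for $\sigma_2$ and $u_{11}u_{22}$. It fails for the complex $\sigma_2$, and for Donaldson's operator $u_{tt}\Delta_xu-|D_xu_t|^2$ with at least two $x$ variables.

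(b) Let $\Psi$ be a linear map of $\cS^n$ onto a space of real, complex or quaternionic Hermitian matrices. Assume that $\Psi(I)=I$ and that $\Psi$ sends nonzero nonnegative matrices to nonzero nonnegative matrices. Then $\sigma_k\circ\Psi$ has simple faces, because a nonnegative matrix of rank less than $k$ can be enlarged to one of rank $k-1$. For example,
\[
\det\bigl(D^2u+(u_{d+1,d+1}+\dots+u_{nn})I\bigr)=f,\qquad 1\le d<n,
\]
has degree $n$, and its degenerate subspaces are those of $\R^d$, with $r(V)=\dim V$. It has interior regularity for $d=1$, and threshold $\frac{d-1}{d+1}$ for $d\ge2$. Thus the degree determines neither answer.

(c) A product of pairwise nonproportional linear operators has simple faces: take $A$ in the relative interior of a facet containing $\Pi_V$.

(d) Consider the product of all $p$-fold sums of the eigenvalues of $D^2u$, with $p<n$, or the Lagrangian Monge--Amp\`ere operator \cite{HL2}. Each degenerate subspace lies in one with $r(V)=k-1$. So these operators have simple faces, and the threshold is $1-\frac2k$ when $k\ge3$.

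\smallskip
The threshold $1-\frac2k$ was known for the real Monge--Amp\`ere equation, by Urbas \cite{U88} and Caffarelli \cite{Ca}. It was obtained recently for $\sigma_k$ by Lyu \cite{Ly} and for the complex Monge--Amp\`ere equation by Deng et al.\ \cite{De}; see also \cite{JLZ}. We recover these cases and the $\sigma_2$ estimates of \cite{LW,CZZ}, but do not claim them as new.

Multiple zeros of $P$ can improve regularity. For degenerate $V$ with $r=r(V)$, set
\[
\mu^V_i(M)=\lim_{t\to\infty}\lambda_{r+i}(M+t\Pi_V),\qquad 1\le i\le k-r .
\]
Let $j(V)\ge1$ be the smallest multiplicity, over $M\in\cS^n$, of the least of these numbers, and let
\[
\beta(P)=\max_{V\text{ degenerate}}\ \frac{2r(V)}{r(V)+j(V)} .
\]
Consider the following weakening of \eqref{R}:
\begin{equation}\label{C}
r(V)\le j(V)\text{ for all degenerate }V,\text{ with equality only for lines.}
\end{equation}
We write $\cC^\beta=C^{1,\beta-1}$ for $1<\beta<2$, and $\cC^1=C^{0,1}$.

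\begin{theorem}\label{T3}
Let $P$ be any G\aa rding operator, and let $u\in\cC^\beta(B_1)$, $1\le\beta<2$, be a viscosity solution of \eqref{eq}. If $\beta>\beta(P)$, or if \eqref{C} holds, then
\[
\|u\|_{C^{2,\gamma}(B_{1/2})}\le C\bigl(P,\beta,\gamma,\inf f,\|f\|_{C^\gamma},\|u\|_{\cC^\beta(B_1)}\bigr).
\]
\end{theorem}

In two further classes the classification needs no assumption on faces.

\begin{theorem}\label{T4}
{\rm(i)} Let $k\le3$. All Lipschitz viscosity solutions of $P(D^2u)=1$ are smooth if and only if \eqref{C} holds.

{\rm(ii)} Let $P$ be a unitarily invariant polynomial of the complex Hessian. All viscosity solutions of $P(D^2u)=1$ are smooth if and only if $0$ is the only degenerate subspace.
\end{theorem}

For other operators without simple faces, Theorem \ref{T3} and our examples (Proposition \ref{sing}) need not match. We leave that case open.

The proofs for $\sigma_2$ in \cite{WY,Qi,SY,Fan} rest on Jacobi inequalities, and those in \cite{LW,CZZ} on the divergence structure and on Pogorelov estimates of Chou--Wang type \cite{CW}. These tools are not available for general $P$. We use instead the concavity of $P^{1/k}$, which makes averages of $u$ subsolutions. There are two difficulties.

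The first is to localize the maximum principle. From mollifications of $u$ at many scales we build a bounded function whose linearized Laplacian exceeds any given $N$ wherever the linearization is sufficiently degenerate. In the borderline case $r(V)=j(V)$, failure would force a derivative of $u$ to increase by a fixed amount on each of too many dyadic scales. These weights are modeled on Catlin's property (P) \cite{Cat} and Kohn's superlogarithmic estimates \cite{Ko}.

The second is that $f$ cannot be differentiated. We maximize the mean value excess of $u$ over both the center and the radius. At the maximum, strict concavity absorbs the oscillation of $f$. A related use of averaging across scales appears for $\sigma_2$ in \cite[Section 2]{CZZ}, and comparisons of $u$ with its averages are central in \cite{HS,Ly}.

Section \ref{S2} contains preliminaries. Sections \ref{S3} and \ref{S4} give the weights and the resulting decay inequality. Section \ref{S5} proves a gradient estimate, and Section \ref{S6} constructs singular solutions. The main theorems are proved in Section \ref{S7}.

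\section{Preliminaries}\label{S2}

We write $X:Y=\tr(XY)$, and $\|X\|$, $|X|$ for the operator and Frobenius norms. Set $F=P^{1/k}$ on $\Gamma$, and $g=f^{1/k}$. In Sections \ref{S2}--\ref{S4}, $C$ and $c$ are positive constants depending only on the data in Theorem \ref{T3}.

\subsection{Algebraic Lemmas}
We use the following facts from \cite{Ga,HL}.
\begin{itemize}
\item[(G1)] $\Gamma$ is a convex cone on which $F$ is concave. For $X\in\Gamma$ we have $P(Y+sX)=P(X)\prod(s+\nu_i)$ with real $\nu_i$, and $Y\in\overline\Gamma$ if and only if all $\nu_i\ge0$.
\item[(G2)] $\lambda_i(X+Y)\ge\lambda_i(X)$ for $Y\in\overline\Gamma$. Hence $|\lambda_i(X)-\lambda_i(Y)|\le\|X-Y\|$ for all $X,Y$.
\item[(G3)] The numbers $\lambda_i(X+sY)$ can be relabeled as real analytic functions of $s\in\R$.
\end{itemize}
By (G2), the limits defining $\mu_i^V$ are monotone and finite. The function $\ell=\frac1k\sum\lambda_i$ is linear, so $\ell(X)=B:X$, where $B>0$ and $\tr B=1$. On $\overline\Gamma$ we have $\ell\le\lambda_1\le k\ell$. Put
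\begin{gather*}
\cA=\{a\in\cS^n:\ \tr a=1,\ \ a:X\ge0\text{ for all }X\in\Gamma\},\\
F^*(a)=\inf\{a:X\ ;\ X\in\Gamma,\ F(X)\ge1\}\in[0,1].
\end{gather*}
The set $\cA$ is compact and semialgebraic, and consists of nonnegative matrices. Since $X-\lambda_k(X)I\in\overline\Gamma$,
\begin{equation}\label{low}
\lambda_k(X)\le a:X\qquad\text{for }a\in\cA,\ X\in\cS^n .
\end{equation}

\begin{lemma}\label{ell}
If $a\in\cA$ and $F^*(a)\ge1/\Lambda$, then $a:X\ge(2\Lambda)^{-k}\ell(X)$ on $\overline\Gamma$.
\end{lemma}
\begin{proof}
We may assume $\ell(X)=1$. With $s=1/(2\Lambda)$ we have $P(s^{1-k}X+sI)\ge1$. Thus $2s\le s^{1-k}\,a:X+s$.
\end{proof}

The next lemma is the source of the exponent $\beta(P)$.

\begin{lemma}\label{loc}
Let $a\in\cA$ and $a\Pi_V=0$. Then $V$ is degenerate, and with $r=r(V)$, $j=j(V)$,
\[
P(X)\le\lambda_1(X)^r\,(a:X)^j\,\|X\Pi_{V^\perp}\|^{k-r-j}\qquad\text{for }X\in\Gamma .
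\]
\end{lemma}
\begin{proof}
Degeneracy follows from \eqref{low}. For each $\delta>0$ there is $T$ with $X\le(\|X\Pi_{V^\perp}\|+\delta)I+T\Pi_V$. Hence (G2) gives $\lambda_{r+i}(X)\le\mu^V_i(X)\le\|X\Pi_{V^\perp}\|$. Applying \eqref{low} to $X+t\Pi_V$ shows that the least $\mu_i^V(X)$ is at most $a:X$, and its multiplicity is at least $j$.
\end{proof}

\begin{lemma}\label{loj}
There is $q=q(P)$ with the following property. If $a\in\cA$, $0<\delta\le\frac12$ and $\|a\Pi_{V'}\|\le\delta^q$, then there are $a_0\in\cA$ and $V$ with
\[
a_0\Pi_V=0,\qquad \dim V=\dim V',\qquad\|a-a_0\|+\|\Pi_V-\Pi_{V'}\|\le\delta .
\]
\end{lemma}
\begin{proof}
By the \L ojasiewicz inequality \cite[Section 2.6]{BCR}, on the compact semialgebraic set of pairs $(a,\Pi_V)$, a power of the distance to $\{a\Pi_V=0\}$ is at most $C\|a\Pi_V\|$. Projections at distance less than $1$ have the same rank.
\end{proof}

\begin{lemma}\label{strict}
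Let $X,Y\in\Gamma$ with $F(X),F(Y)\ge1$ and $\ell(X)\le(1-\delta)\ell(Y)$, where $0<\delta<1$. Then $F\bigl(\frac{X+Y}2\bigr)\ge1+c\delta^2$.
\end{lemma}
\begin{proof}
Let $\nu_1$ be the largest $\nu_i$ in (G1). Then $\nu_1X-Y\in\overline\Gamma$, and applying $\ell$ gives $\nu_1\ge1+\delta$. Now use
\[
P\Bigl(\frac{X+Y}2\Bigr)=\sqrt{P(X)P(Y)}\ \prod_i\frac{1+\nu_i}{2\sqrt{\nu_i}} .\qedhere
\]
\end{proof}

\subsection{Test Functions and Mean Values}
Let $u$ be a viscosity solution, and let $\varphi\in C^2$ touch $u$ from below at $x$. Separating $D^2\varphi(x)$ from the convex set $\{X\in\Gamma:F(X)>g(x)\}$, we find $a\in\cA$ with
\begin{equation}\label{test}
a:D^2\varphi(x)\le F^*(a)\,g(x).
\end{equation}
We call $(x,\varphi,a)$ a \emph{test triple}, and write $L=a_{ij}\partial_{ij}$. This operator has constant coefficients.

If $\rho$ is a smooth probability density supported in $\overline B_t$, then
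\begin{equation}\label{avg}
D^2(u*\rho)(x)\in\Gamma,\qquad F\bigl(D^2(u*\rho)(x)\bigr)\ge\inf_{B_t(x)}g .
\end{equation}
Indeed, the sup-convolutions of $u$ satisfy the corresponding inequality almost everywhere, and the singular parts of their Hessians are nonnegative. One applies Jensen's inequality and passes to the limit. In particular $Lu$ is a nonnegative measure for each $a\in\cA$, and so is $\Delta_Bu:=B:D^2u$.

Let $|y|_B=|B^{-1/2}y|$ and $E_t(x)=\{y:|y-x|_B<t\}\subset B_t(x)$, with $E_t=E_t(0)$. Define
\[
m(x,t)=\fint_{\mathbb S^{n-1}}u(x+tB^{1/2}\xi)\,d\xi-u(x),\qquad \overline m(x,t)=\frac1t\int_0^tm(x,s)\,ds .
\]
With $\varpi=n|E_1|$, consider the following kernels, extended by zero outside $E_t$:
\[
K_t(y)=\frac1\varpi\int_{|y|_B}^ts^{1-n}ds,\qquad \overline K_t=\frac1t\int_0^tK_s\,ds,\qquad\rho_t(y)=\frac{|y|_B^{1-n}}{\varpi t}.
\]
Green's formula and polar coordinates give
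\begin{equation}\label{green}
m=K_t*\Delta_Bu,\qquad\overline m=\overline K_t*\Delta_Bu=u*\rho_t-u,\qquad \overline K_t\le K_t\le t^2\rho_t .
\end{equation}
The integrals of $K_t$, $\overline K_t$, $\rho_t$ are $\frac{t^2}{2n}$, $\frac{t^2}{6n}$, $1$. Moreover $m$ is nondecreasing in $t$, and
\begin{equation}\label{mass}
(\Delta_Bu)(E_t(x))\le Ct^{n-2}m(x,2t),\qquad m(x,t)\le2\overline m(x,2t).
\end{equation}

\begin{lemma}\label{EK}
If $m(x,t)\le Ct^2$ on $B_{3/4}$ for all small $t$, then $\|u\|_{C^{2,\gamma}(B_{1/2})}\le C$.
\end{lemma}
\begin{proof}
By \eqref{green}, $0\le\Delta_Bu\le C$. Hence $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $F(D^2u)=g$ almost everywhere. So $D^2u$ takes values in a set $\mathcal K=\{c\le\lambda_k\le\lambda_1\le C\}$. We enlarge $\mathcal K$ so that $D^2u$ stays a fixed distance from its boundary.

For $X\in\mathcal K$ we have $\tr DF(X)=\frac{F(X)}k\sum\lambda_i^{-1}\in[1,C]$, and $DF(X):Y\ge F(Y)$ on $\Gamma$. By Lemma \ref{ell}, $cI\le DF(X)\le CI$. Thus $\widetilde F(M)=\inf_{X\in\mathcal K}DF(X):M$ is concave, uniformly elliptic, and equal to $F$ on $\mathcal K$. The strong solution $u$ of $\widetilde F(D^2u)=g$ is a viscosity solution \cite{Li}. The Evans--Krylov and Caffarelli estimates \cite[Chapters 6 and 8]{CC} give a $C^{2,\alpha_0}$ bound for some $\alpha_0>0$.

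Finally, subtract a Taylor polynomial and rescale. The solution becomes small in $L^\infty$ and the right-hand side small in $C^\gamma$, for an operator that is smooth near $0$. The small perturbation theorem \cite{Sa}, in the form \cite[Theorem 5.1]{Fan}, then gives the exponent $\gamma$.
\end{proof}

\section{Bounded Weights}\label{S3}

In this section and the next, $u$ is a Lipschitz solution and $\Omega\subset B_{15/16}$ is a ball. Fix $J\ge12$ with $B_6\subset E_{J/2}$, and put $t_0=1/(100J)$.

\begin{definition}
Let $3\le N\le\Lambda$. An \emph{$(N,\Lambda)$-weight} on $\Omega$ is a function $G(x,z)=G_0(x)-bz$, with $G_0$ smooth and $b\ge0$, such that $0\le G(x,u(x))\le1$ on $\Omega$ and every test triple with $x\in\Omega$ satisfies
\[
L[G(\cdot,\varphi)](x)\ge
\begin{cases}N&\text{if }F^*(a)\le1/\Lambda,\\-\Lambda&\text{otherwise.}\end{cases}
\]
\end{definition}

\begin{proposition}\label{weight}
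Suppose that $m(x,2Jt)\le\omega(t)$ for $x\in\Omega$ and $t\le t_0$. For each $N\ge3$ there is an $(N,\Lambda)$-weight on $\Omega$ with:
\begin{itemize}
\item[(a)] $\Lambda\le N^C$, if $\omega=Ct^\beta$ with $1\le\beta<2$ and $\beta>\beta(P)$;
\item[(b)] $\Lambda\le\exp(N^C)$, if \eqref{C} holds and $\omega=Ct$;
\item[(c)] $\Lambda\le\exp(C(\log N)^C)$, if \eqref{C} holds and $\omega=Ct\exp(-|\log t|^\sigma)$ with $0<\sigma<1$. Here $C$ also depends on $\sigma$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1. One scale.} Let $\chi_t$ be the uniform probability density on $E_t$, and let $\eta_t=\chi_{t/2}*\chi_{t/4}*\cdots$. This density is smooth, since its Fourier transform decays faster than any power. It depends only on $|y|_B$, and it is log-concave with support $\overline E_t$, hence positive on $E_t$. Put $v_t=u*\eta_t$ and $X_t=D^2v_t$. Then
\begin{equation}\label{vt}
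v_{2t}=\chi_t*v_t,\qquad|Dv_t|\le C,\qquad\|X_t\|\le C/t,\qquad P(X_t)\ge c .
\end{equation}
In all three cases $ct^2\le\omega(t)\le Ct$. Define
\[
G_t(x,z)=\frac{v_{2Jt}(x)-z}{\omega(t)}+c_1\bigl(\eta_{Jt}*|Dv_{t/2}|^2\bigr)(x),
\]
so that $0\le G_t(x,u(x))\le C$ on $\Omega$. For a test triple, set
\[
e_t=\sup_{B_{5t}(x)}\Bigl(\frac{a:X_t}{\omega(t)}+|X_ta^{1/2}|^2\Bigr).
\]
We claim that for small $c_1$,
\begin{equation}\label{one}
L[G_t(\cdot,\varphi)](x)\ge c\,e_t-Ct^{-2}F^*(a).
\end{equation}

To see this, compute
\[
L|Dv_{t/2}|^2=2|X_{t/2}a^{1/2}|^2+2Dv_{t/2}\cdot D(Lv_{t/2}).
\]
Since $Lu$ is a nonnegative measure and $\eta_{2Jt}\ge ct^{-n}$ on $E_{3Jt/2}$,
\[
\sup_{E_{Jt}(x)}t\,|D(Lv_{t/2})|+\sup_{B_{5t}(x)}a:X_t\le C\,Lv_{2Jt}(x).
\]
As $\omega\le Ct$, the third order term is absorbed by half of $Lv_{2Jt}(x)/\omega$. Next, $X_t=\chi_{t/2}*X_{t/2}$, so Jensen's inequality gives
\[
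\sup_{B_{5t}(x)}|X_ta^{1/2}|^2\le C\bigl(\eta_{Jt}*|X_{t/2}a^{1/2}|^2\bigr)(x).
\]
Together with \eqref{test}, this proves \eqref{one}.

\emph{Step 2. Reduction to a degenerate subspace.} We will choose finite sets $T_{n-1},\dots,T_0\subset(0,t_0]$, in this order and independently of the test triple. Put
\[
\kappa_n=\frac1n,\qquad R_d=\frac N{\kappa_{d+1}},\qquad\tau_d=\min T_d,\qquad\kappa_d=\tau_d^{3q}.
\]
The set $T_d$ will depend only on $R_d$. Define
\[
G=c_2\sum_{d=0}^{n-1}\frac1{\#T_d}\sum_{t\in T_d}G_t,\qquad\Lambda=N+C\max_d\tau_d^{-2},
\]
where $c_2$ is chosen so that $G(x,u(x))\le1$. By \eqref{one}, we always have $L[G(\cdot,\varphi)]\ge-\Lambda$.

Suppose, for a contradiction, that some test triple has $F^*(a)\le1/\Lambda$ and $L[G(\cdot,\varphi)](x)<N$. Then \eqref{one} gives
\begin{equation}\label{cost}
\frac1{\#T_d}\sum_{t\in T_d}e_t\le C_1N\qquad\text{for every }d .
\end{equation}
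Let $\alpha_1\le\dots\le\alpha_n$ be the eigenvalues of $a$, and let $\alpha_0=0$. Fix the largest $d\le n-1$ with $\alpha_d\le\kappa_d$. Then $\alpha_{d+1}\ge\kappa_{d+1}$. Apply Lemma \ref{loj}, with $\delta=\tau_d^3$, to the span of the first $d$ eigenvectors. We obtain $a_0$ and a degenerate $V$ of dimension $d$. By \eqref{vt}, for $t\in T_d$ we have on $B_{5t}(x)$
\begin{equation}\label{near}
a_0:X_t\le(e_t+C)\,\omega(t),\qquad\|X_t\Pi_{V^\perp}\|\le(e_t/\kappa_{d+1})^{1/2}+C .
\end{equation}
Call $t\in T_d$ \emph{good} if $e_t\le2C_1N$. By \eqref{cost}, at least half of the scales are good. With $r=r(V)$ and $j=j(V)$, Lemma \ref{loc} yields
\begin{equation}\label{key}
c\le R_d^{\,k}\,\lambda_1(X_t)^r\,\omega(t)^j\qquad\text{on }B_{5t}(x),\text{ for good }t .
\end{equation}

\emph{Step 3. Cases where one scale suffices.} By \eqref{mass}, $\lambda_1(X_t)\le k\ell(X_t)\le C\omega(t)/t^2$ on $B_{5t}(x)$. Moreover,
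\[
\Bigl(\frac{\omega}{t^2}\Bigr)^r\omega^j\le
\begin{cases}
Ct^{\beta-\beta(P)}&\text{in case (a)},\\
Ct&\text{in case (b) with }d\ne1,\\
C\exp(-|\log t|^\sigma)&\text{in case (c)}.
\end{cases}
\]
In these cases let $T_d$ consist of a single scale, small enough to contradict \eqref{key}. We can arrange $|\log\tau_d|\le C\log R_d$ in the first two cases, and $|\log\tau_d|\le C(\log R_d)^{1/\sigma}$ in the third.

\emph{Step 4. Case (b) with $d=1$.} Write $R=R_1$ and take
\[
T_1=\{2^{-i}t_*:1\le i\le S\},\qquad S=\lceil C_2R^k\rceil,\qquad t_*=\min\{t_0,(RS)^{-1}\}.
\]
Here $V=\R e$ for a unit vector $e$. By \eqref{cost} and \eqref{near}, for \emph{every} $t\in T_1$,
\[
\|X_t\Pi_{V^\perp}\|\le C\sqrt{RS}\qquad\text{on }B_{5t}(x).
\]
Since $r\le j$ and $\lambda_1(X_t)\ge c$, \eqref{key} gives $\ell(X_t)\ge cR^{-k}/t$ for good $t$. For the other scales, $\ell(X_t)>0$. Also $\ell(X)=B_{ee}X_{ee}+O(\|X\Pi_{V^\perp}\|)$. Hence on $B_{5t}(x)$,
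\[
(X_t)_{ee}\ge\frac{c}{R^kt}\,\mathbf 1_{\{t\text{ good}\}}-C\sqrt{RS}.
\]
Consider $p(t)=\partial_ev_t(x+2te)$. By \eqref{vt},
\[
p(2t)-p(t)=\fint_{E_t}\int_0^1X_t\bigl(x+2te+s(2te+y)\bigr)e\cdot(2te+y)\,ds\,dy .
\]
All points involved lie in $B_{5t}(x)$, and $t\le(2te+y)\cdot e\le3t$. Therefore
\[
p(2t)-p(t)\ge cR^{-k}\,\mathbf 1_{\{t\text{ good}\}}-Ct\sqrt{RS}.
\]
The sum over $T_1$ telescopes, and $|p|\le C$. We get $C\ge cSR^{-k}$, which is false for large $C_2$.

Thus $G$ is a weight. The bounds on $\Lambda$ follow by composing the $n$ bounds for the $\tau_d$. In case (b), the exponential loss of Step 4 occurs only once.
\end{proof}

\section{Decay Inequality}\label{S4}

For $0<\eps\le t_0$ put
\[
W_\eps(x)=\sup_{\eps\le t\le t_0}\frac{\overline m(x,t)}{t^2}\le\frac C\eps .
\]

\begin{proposition}\label{decay}
If there is an $(N,\Lambda)$-weight on $\Omega\supset\overline B_\varrho(x_0)$, then
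\[
W_\eps(x_0)\le C\Lambda^k+Ce^{-c\varrho\sqrt N}\sup_{B_\varrho(x_0)}W_\eps .
\]
\end{proposition}

\begin{proof}
Let $t_1=c_0\Lambda^{-(k+1)/2}$, with $c_0$ small. Radii $t\ge t_1$ contribute at most $C/t_1\le C\Lambda^k$, so we may assume $\eps<t_1$. Put
\[
h(x)=\cosh\bigl(\sqrt{N/12}\,|x-x_0|\bigr),\qquad\phi(z)=5-(1+z)^2,\qquad\theta(t)=t^2(2-t^{\gamma/4}),
\]
and $w=h\,\phi(G(\cdot,u))$. Then $h\le w\le4h$.

Let $u_s=u*\eta_s$, where $s$ will tend to $0$ with everything else fixed. Denote the mean values of $u_s$ by $m_s$ and $\overline m_s$. Note that $0\le u_s-u\le Cs$. Set
\[
Q=\max_{\overline B_\varrho(x_0)\times[\eps,t_1]}\frac{u_s*\rho_t-u}{\theta(t)\,w}.
\]
The numerator equals $\overline m_s+(u_s-u)$. If the maximum is attained over $\partial B_\varrho(x_0)$, then $Q\le Ce^{-c\varrho\sqrt N}(\sup W_\eps+Cs\eps^{-2})$. If it is attained at $t=t_1$, then $Q\le C/t_1$. So it suffices to show $Q\le C\Lambda^k$ when $Q\ge1$ and the maximum point $(x,t)$ has $x\in B_\varrho(x_0)$ and $t<t_1$. Put $v=u_s*\rho_t$. For small $s$,
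\begin{equation}\label{big}
\overline m_s(x,t)\ge\tfrac12Q\theta w\ge\tfrac12\eps^2 .
\end{equation}

\emph{Step 1. Variation of the radius.} We have $t\partial_t\overline m_s=m_s-\overline m_s$, and $t\theta'/\theta=2-\delta$ with $\frac\gamma8t^{\gamma/4}\le\delta<1$. The $t$-derivative of the quotient is nonpositive at $(x,t)$. Hence $m_s-\overline m_s\le(2-\delta)(\overline m_s+Cs)$. By \eqref{big}, for small $s$,
\[
m_s\le3\bigl(1-\tfrac\delta6\bigr)\overline m_s .
\]
Consider the probability densities $k_1=2nK_t/t^2$ and $k_2=6n\overline K_t/t^2$. By \eqref{green}, $\frac12(k_1+k_2)\le4n\rho_t$, so
\[
\rho_t=\frac1{4n}\cdot\frac{k_1+k_2}2+\Bigl(1-\frac1{4n}\Bigr)k_3
\]
for a third probability density $k_3$. Let $Y_i=(k_i*D^2u_s)(x)$. Then $\ell(Y_1)\le(1-\frac\delta6)\ell(Y_2)$, and $F(Y_i)\ge g(x)-Ct^\gamma$ by \eqref{avg}. Concavity and Lemma \ref{strict} give, for small $c_0$,
\begin{equation}\label{sub}
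F(D^2v(x))\ge\bigl(g(x)-Ct^\gamma\bigr)\bigl(1+ct^{\gamma/2}\bigr)\ge g(x).
\end{equation}

\emph{Step 2. Variation of the center.} The function
\[
\Theta(y,z)=v(y)-z-Q\theta\,h(y)\,\phi(G(y,z))
\]
satisfies $\Theta(y,u(y))\le0$, with equality at $y=x$. Also $\Theta_z\le-1$ at $(x,u(x))$. So $\Theta(y,\varphi(y))=0$ defines a smooth function $\varphi$ touching $u$ from below at $x$. Complete it to a test triple, and write $\widetilde G=G(\cdot,\varphi)$ and $\widetilde w=h\phi(\widetilde G)$. Then
\begin{equation}\label{id}
Lv-L\varphi=Q\theta\,L\widetilde w\qquad\text{at }x .
\end{equation}
At $x$ we have $1\le\phi\le4$, $-4\le\phi'\le-2$ and $\phi''=-2$. Also $|Dh|^2\le\frac N{12}h^2$ and $Lh\le\frac N{12}h$. Thus
\begin{align*}
L\widetilde w&\le\tfrac N3h+8|Dh|\,|a^{1/2}D\widetilde G|-2h|a^{1/2}D\widetilde G|^2+h\phi'L\widetilde G\\
&\le h\bigl(N+\phi'L\widetilde G\bigr).
\end{align*}

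\emph{Case I: $F^*(a)\le1/\Lambda$.} Then $L\widetilde G\ge N$, so $L\widetilde w<0$. But \eqref{sub} and \eqref{test} give $Lv\ge F^*(a)g(x)\ge L\varphi$. This contradicts \eqref{id}.

\emph{Case II: $F^*(a)>1/\Lambda$.} Then $L\widetilde w\le5\Lambda w$. By \eqref{green} and \eqref{big}, $\ell(D^2v)\ge\overline m_s/t^2\ge Qw/2$. Lemma \ref{ell} and \eqref{id} give
\[
\frac{Qw}{2(2\Lambda)^k}\le C+10\,t_1^2\Lambda\,Qw .
\]
For small $c_0$ the last term is absorbed, and $Q\le C\Lambda^k$.
\end{proof}

\section{Gradient Estimate}\label{S5}

The following estimate uses the method of Ishii--Lions \cite{IL}.

\begin{proposition}\label{grad}
Suppose that every degenerate subspace has dimension at most one. Then every bounded viscosity solution of \eqref{eq} is Lipschitz in $B_{3/4}$, with a constant depending only on $P$, $\sup f$ and $\|u\|_{L^\infty}$.
\end{proposition}

\begin{proof}
The kernel of any $a\in\cA$ is degenerate. By compactness, the second smallest eigenvalue of $a$ is therefore at least $c$.

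Fix $x_0\in B_{3/4}$, let $\zeta(s)=s-s^{3/2}$, and consider
\[
u(x)-u(y)-M\zeta(|x-y|)-C_0|x-x_0|^2,\qquad x,y\in\overline B_{1/8}(x_0).
\]
It suffices to show that this is nonpositive when first $C_0$ and then $M$ are large. Otherwise it has a positive interior maximum, at which $0<s=|x-y|\le C/M$. Put
\[
e=\frac{x-y}s,\qquad z=\frac{M\zeta'(s)}s,\qquad Z=M\zeta''(s)\,e\otimes e+z(I-e\otimes e).
\]
For large $M$ we have $M|\zeta''|\le z/4$. So $Z'=Z+2Z^2/z$ satisfies $Z'\le3zI$ and $Z'_{ee}\le-\frac38Ms^{-1/2}$. The theorem on sums \cite[Theorem 3.2]{CIL}, with parameter $1/z$, gives matrices $X\ge-3zI$ and $Y$ with
\begin{equation}\label{sums}
X\xi\cdot\xi-Y\xi'\cdot\xi'\le Z'(\xi-\xi')\cdot(\xi-\xi')\qquad\text{for all }\xi,\xi' ,
\end{equation}
such that $X+2C_0I$ and $Y$ are limits of Hessians of upper and lower test functions. Hence $X+2C_0I\in\overline\Gamma$, and $a:Y\le C$ for some $a\in\cA$.

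Taking $\xi=\xi'+X\xi'/(6z)$ in \eqref{sums} gives $X-Y\le-X^2/(6z)$. Therefore $a:X^2\le Cz$. Let $e'$ be a unit eigenvector for the least eigenvalue of $a$. Then $\|X\Pi_{e'^\perp}\|\le C\sqrt z$. Since $\ell(X)\ge-2C_0$, also $X_{e'e'}\ge-C\sqrt z$. So $X\ge-C\sqrt{M/s}\,I$. On the other hand, \eqref{sums} with $\xi=e$ and $\xi'=0$ gives $X_{ee}\le-\frac38Ms^{-1/2}$. This is impossible for large $M$.
\end{proof}

\section{Singular Solutions}\label{S6}

Without symmetry, Pogorelov's ansatz gives only a subsolution. We obtain a solution with the same regularity as an envelope, using the classical translation argument for envelopes (compare \cite{BT}).

\begin{proposition}\label{sing}
Let $V\ne0$ be degenerate and $r=r(V)$. Let $A\in\cS^n$ be such that the least $\mu_i^V(A)$ is $0$, and let $j$ be its multiplicity. Assume one of the following.
\begin{itemize}
\item[(i)] $r>j$ and $A\in\overline\Gamma$. In this case put $\beta=2r/(r+j)$.
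\item[(ii)] $r\ge j$ and $r(U)=r$ for every hyperplane $U$ of $V$. In this case put $\beta=1$.
\end{itemize}
Then $P(D^2u)=1$ has a viscosity solution $u\in\cC^\beta(B_1)$ which, near the origin, belongs to no $\cC^{\beta'}$ with $\beta'>\beta$. It is a uniform limit of smooth solutions that are bounded in $\cC^\beta(B_1)$.
\end{proposition}

\begin{proof}
Write $x=(y,z)\in V\times V^\perp$, and put $q_A=\frac12Ax\cdot x$ and $\psi=|y|^\beta(1+|z|^2)$.

\emph{Step 1. A subsolution.} For small $|x|$ and $y\ne0$, we claim that
\begin{equation}\label{psi}
D^2\psi-c\bigl(|y|^{\beta-2}\Pi_V+|y|^\beta I\bigr)\in\overline\Gamma .
\end{equation}
The $zz$ block of $D^2\psi$ is $2|y|^\beta\Pi_{V^\perp}$, and the mixed block is $O(|y|^{\beta-1}|z|)$. In case (i) the $yy$ block is at least $\beta(\beta-1)|y|^{\beta-2}\Pi_V$, so \eqref{psi} follows from Cauchy's inequality.

In case (ii) the $yy$ block is at least $|y|^{-1}\Pi_U$, where $U=V\cap y^\perp$. The same argument applies once we know that $\Pi_U-c\Pi_V\in\overline\Gamma$. By (G2), $\rk_P(\Pi_U+s\Pi_V)=r$ for $s\ge0$. So $\tau^{k-r}$ divides the polynomial $P(\Pi_U+s\Pi_V+\tau I)$ for all real $s$. If $|s|<\min_U\lambda_r(\Pi_U)$, the first $r$ eigenvalues remain positive, and hence the others vanish. This proves \eqref{psi}.

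For large $t$, the eigenvalue $\lambda_i(A+t\Pi_V)$ is at least $ct$ if $i\le r$, and at least $c$ if $r<i\le k-j$. In case (i) the last $j$ eigenvalues are nonnegative. In case (ii) they are at least $-C/t$. Indeed, by (G3), $\lambda_k(\Pi_V+sA)$ agrees for small $s\ge0$ with an analytic function, whose value and derivative at $0$ vanish.

Take $t=cM|y|^{\beta-2}$ and $s=cM|y|^\beta$, with $M$ large. In case (ii), $st=c^2M^2$, so $s-C/t\ge s/2$. In both cases \eqref{psi} and (G2) show that $A+MD^2\psi\in\Gamma$ and
\[
P(A+MD^2\psi)\ge ct^rs^j\ge cM^{r+j}|y|^{\beta(r+j)-2r}\ge1 .
\]
No $C^2$ function touches $\psi$ from above on $\{y=0\}$. Hence $q_A+M\psi$ is a viscosity subsolution in a small ball $B_{3\varrho}$.

Choose $R$ large. Let $\underline u=\max\{q_A+M\psi,\,R(|x|^2-4\varrho^2)\}$ in $B_{3\varrho}$, and $\underline u=R(|x|^2-4\varrho^2)$ outside. This is a subsolution in $\R^n$, equal to $q_A+M\psi$ in $B_{3\varrho/2}$.

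\emph{Step 2. Envelopes.} For $0\le\eps\le1$ put
\[
\Phi_\eps=q_A+2M(|y|^2+\eps^2)^{\beta/2}+R'\,\frac{(|x|^2-\varrho^2)^2}{1+|x|^2},
\]
with $R'$ so large that $\Phi_0\ge\underline u$. Let $u_\eps$ be the supremum of all locally bounded, upper semicontinuous subsolutions in $\R^n$ lying below $\Phi_\eps$. Its upper semicontinuous regularization is a competitor, so $u_\eps$ is a subsolution \cite[Section 4]{CIL}. Clearly $\underline u\le u_0\le u_\eps\le u_0+2M\eps^\beta$.

The average of two subsolutions is a subsolution, since by \eqref{avg} it is a decreasing limit of smooth ones. For $|h|\le1$, the function $\frac12[u_\eps(\cdot+h)+u_\eps(\cdot-h)]-C|h|^\beta$ is therefore a competitor. Thus the mean values of $u_\eps$ satisfy $m(x,t)\le Ct^\beta$, and \eqref{mass} gives $(\Delta_Bu_\eps)(E_t(x))\le Ct^{n-2+\beta}$. If $\beta>1$, the standard estimate for Newtonian potentials of such measures bounds $u_\eps$ locally in $C^{1,\beta-1}$, uniformly in $\eps$.

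If $\beta=1$, put $\tilde q=q_A+R'|x|^2$. Then $\Phi_\eps-\tilde q$ is globally Lipschitz, and $\tilde q(\cdot+h)-\tilde q$ is affine. So $(u_\eps-\tilde q)(\cdot+h)+\tilde q-C|h|$ is a competitor. This gives a uniform Lipschitz bound for $u_\eps-\tilde q$.

\emph{Step 3. The singularity.} We claim that $u_0=q_A$ on the disk $D=\{y=0,\ |z|\le\varrho\}$. We know that $u_0\ge q_A$ on $D$, and that $u_0\le\Phi_0=q_A$ on its rim. If the claim fails, then for some small $\delta>0$ and all large $t$, the function $u_0-q_A+\delta|z|^2-t|y|^2$ has an interior maximum in $\{|y|\le1,\ |z|\le\varrho\}$. Then $A-2\delta I+(2t+2\delta)\Pi_V\in\Gamma$. But $\lambda_k$ of this matrix is at most $-2\delta$, a contradiction.

In particular $u_0(0)=0<\Phi_0(0)$. So there is a fixed ball about $0$ on which $u_\eps<\Phi_\eps$ for all small $\eps\ge0$. By Perron's argument \cite[Lemma 4.4]{CIL}, $u_\eps$ solves the equation there. Since $u_0-q_A\ge M|y|^\beta$ near $0$, with equality at $0$, the function $u_0$ is not in $\cC^{\beta'}$ for any $\beta'>\beta$.

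For $\eps>0$ the Hessian of $\Phi_\eps$ is bounded, so Step 2 gives $m(x,t)\le C_\eps t^2$. By Lemma \ref{EK} and Schauder theory, $u_\eps$ is smooth in the fixed ball. Rescaling to $B_1$ finishes the proof.
\end{proof}

\section{Proof of Main Theorems}\label{S7}

\begin{proof}[Proof of Theorem \ref{T3}]
If $\beta>\beta(P)$, then $m(x,t)\le Ct^\beta$ and we go directly to Step 3. Otherwise \eqref{C} holds, and $\beta=\beta(P)=1$.

\emph{Step 1.} Use Proposition \ref{weight}(b) on $B_{15/16}$ with $N=|\log\eps|^{3\sigma}$. Fix $\sigma>0$ so small that $\Lambda^k\le\eps^{-1/2}$ for small $\eps$. Proposition \ref{decay} gives
\[
W_\eps\le C\eps^{-1/2}+C\eps^{-1}\exp\bigl(-c|\log\eps|^{3\sigma/2}\bigr)\qquad\text{on }B_{7/8}.
\]
By \eqref{mass}, $m(x,2Jt)\le Ct\exp(-|\log t|^\sigma)$ there.

\emph{Step 2.} Use Proposition \ref{weight}(c) on $B_{7/8}$ with $N=|\log\eps|^4$. For small $\eps$ we again have $\Lambda^k\le\eps^{-1/2}$, and now $\eps^{-1}e^{-c\sqrt N}\le1$. Hence $W_\eps\le C\eps^{-1/2}$ on $B_{13/16}$, so $m(x,t)\le Ct^{3/2}$ there. The exponent $\frac32$ exceeds $\beta(P)$.

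\emph{Step 3.} Proposition \ref{weight}(a) now applies on $B_{13/16}$. Let $M(R)=\sup_{B_R}W_\eps$, which is finite. Taking $N=C\varrho^{-2}$ in Proposition \ref{decay}, we find
\[
M(R)\le C\varrho^{-C}+\tfrac12M(R+\varrho)\qquad\text{for }\tfrac34\le R<R+\varrho\le\tfrac{13}{16}.
\]
The standard iteration lemma \cite[Lemma 4.3]{HanLin} gives $M(3/4)\le C$, independently of $\eps$. Thus $m(x,t)\le Ct^2$ on $B_{3/4}$, and Lemma \ref{EK} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Condition \eqref{R} implies \eqref{C}. So the estimate in Theorem \ref{T1} follows from Proposition \ref{grad}, Theorem \ref{T3} and a covering argument. The estimate in Theorem \ref{T2} follows from Theorem \ref{T3}, because $\beta(P)\le\frac{2r}{r+1}<1+\alpha$.

Now let $P$ have simple faces and violate \eqref{R}. If $r\ge2$, choose a degenerate $V$ with $r(V)=r$. If $r=1$, there is a degenerate $V$ with $\dim V\ge2$, and all its nonzero subspaces $U$ have $r(U)=1$. In either case choose $A_0\in\overline\Gamma$ with $\rk_P(A_0+\Pi_V)=k-1$, and put $A=A_0+\Pi_V$. By (G2),
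\[
\lambda_i(A)\le\lambda_i(A+t\Pi_V)\le(1+t)\lambda_i(A)\qquad\text{for }t\ge0 .
\]
So the least $\mu_i^V(A)$ is $0$, and it is simple. Proposition \ref{sing} applies with $j=1$, in case (i) if $r\ge2$ and in case (ii) if $r=1$. The Hessians of the smooth approximating solutions are unbounded on $B_{1/2}$, since otherwise their limit would be $C^{1,1}$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Sufficiency follows from Theorems \ref{T3} and \ref{T1}. We prove necessity.

(i) Suppose that \eqref{C} fails at $V$. Since $r(V)+j(V)\le k\le3$, there are two cases. If $r(V)=2$, use Proposition \ref{sing}(i) with $A=0$. Otherwise $r(V)=j(V)=1$ and $\dim V\ge2$. Choose $M$ whose least $\mu_i^V(M)$ is simple, and subtract that multiple of $I$. Proposition \ref{sing}(ii) applies to the resulting matrix.

(ii) Suppose that there is a nonzero degenerate subspace, and let $V$ be a maximal one. The Hermitian part of a projection is comparable to the projection onto the complex span of its range. Hence $r(U)$ depends only on the complex span of $U$. It follows that $V$ is complex, and that $r(U)=r(V)$ for every real hyperplane $U$ of $V$.

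Let $V_1$ be a complex line orthogonal to $V$. By maximality, $P(s\Pi_V+t\Pi_{V_1})$ is a nonzero form of degree $k$. By (G2), its degree is at most $r(V)$ in $s$ and at most $r(V_1)$ in $t$. Unitary invariance gives $r(V_1)\le r(V)$. Therefore $k-r(V)\le r(V)$, and Proposition \ref{sing}(ii) applies with $A=0$ and $j=k-r(V)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. 37 (1976).

\bibitem{Bl} Z. B\l ocki, \emph{On the regularity of the complex Monge--Amp\`ere operator}, Contemp. Math. 222 (1999).

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Ca} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990).

\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.

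\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985).

\bibitem{Cat} D. Catlin, \emph{Global regularity of the $\bar\partial$-Neumann problem}, Proc. Sympos. Pure Math. 41 (1984).

\bibitem{CZZ} R. Chen, X. Zhou and R. Zhu, \emph{Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation}, arXiv:2608.29484.

\bibitem{CW} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. 54 (2001).

\bibitem{CIL} M. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem{De} J. Deng, J. Hu, L. Huang, J. Liu, L. Sheng and X. Zhang, \emph{An optimal interior $C^{2,\beta}$ estimate for the complex Monge--Amp\`ere equation}, arXiv:2611.41865.

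\bibitem{Fan} Z. Fan, \emph{Hessian estimates for the sigma-2 equation with variable right-hand side terms in dimension 4}, arXiv preprint, September 2025.

\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959).

\bibitem{HanLin} Q. Han and F. Lin, \emph{Elliptic Partial Differential Equations}, 2nd ed., Amer. Math. Soc., 2011.

\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{G\aa rding's theory of hyperbolic polynomials}, Comm. Pure Appl. Math. 66 (2013); and \emph{Hyperbolic polynomials and the Dirichlet problem}, arXiv preprint, 2009.

\bibitem{HL2} F. R. Harvey and H. B. Lawson, \emph{Lagrangian potential theory and a Lagrangian equation of Monge--Amp\`ere type}, Surv. Differ. Geom. 22 (2018).

\bibitem{He} E. Heinz, \emph{On elliptic Monge--Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. 7 (1959).

\bibitem{HS} J. Hu and L. Sheng, \emph{Interior $C^2$ estimates and a Liouville theorem for the complex Monge--Amp\`ere equation under a quadratic lower bound}, arXiv:2610.28375.

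\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem{JLZ} X. Jin, J. Liu and X. Zhang, \emph{Interior regularity of real and complex $k$-Hessian equations}, arXiv:2612.06142.

\bibitem{Ko} J. J. Kohn, \emph{Superlogarithmic estimates on pseudoconvex domains and CR manifolds}, Ann. of Math. 156 (2002).

\bibitem{LW} Z. Li and K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

\bibitem{Li} P.-L. Lions, \emph{A remark on Bony maximum principle}, Proc. Amer. Math. Soc. 88 (1983).

\bibitem{Ly} Y. Lyu, \emph{Interior $W^{2,p}$ regularity for the $k$-Hessian equation}, arXiv:2611.25242.

\bibitem{MS} C. Mooney and O. Savin, \emph{Regularity results for the equation $u_{11}u_{22}=1$}, arXiv:1806.05532.

\bibitem{Po} A. V. Pogorelov, \emph{The Minkowski Multidimensional Problem}, Wiley, 1978.

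\bibitem{Qi} G. Qiu, \emph{Interior Hessian estimates for $\sigma_2$ equations in dimension three}, Front. Math. 19 (2024).

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025).

\bibitem{U88} J. Urbas, \emph{Regularity of generalized solutions of Monge--Amp\`ere equations}, Math. Z. 197 (1988).

\bibitem{U90} J. Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. 39 (1990).

\bibitem{WY} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009).

\end{thebibliography}
\end{document}
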